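\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\reg}{\mathrm{reg}}

\begin{document}

\title[Commuting polarized endomorphisms]{Commuting polarized endomorphisms, their normal forms and the dynamical Manin--Mumford conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
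We consider the Fatou--Julia--Ritt problem for two commuting polarized endomorphisms of an arbitrary complex projective variety, in the remaining case where their degrees are multiplicatively dependent. We give a global normal form. Up to iteration and a generically finite cover, the variety is a bundle over an abelian variety with a torus as structure group, and the two maps are isogenies on the base and coincide on the fibre. We then disprove the dynamical Manin--Mumford conjecture in the form given by Ghioca and Tucker, by an explicit endomorphism of $\PP^4$.
\end{abstract}

\maketitle

\section{Introduction}

A dynamical system with many symmetries is expected to reduce to a simple model. For algebraic maps, the existence of a commuting map has even been proposed as a definition of \emph{integrability} \cite{Ve}. In dimension one the models go back to Fatou, Julia and Ritt \cite{Ri}: two commuting rational functions of degree at least two have a common iterate, unless they are power maps, Chebyshev maps or Latt\`es maps.

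In higher dimension the problem splits into two cases. When the degrees are multiplicatively independent, T.-C. Dinh and N. Sibony \cite{DS} proved that commuting endomorphisms of $\PP^k$ come from affine maps of $\CC^k$. Recently Z. Ji, J. Song and J. Xie \cite{JSX} extended this theorem, under the same assumption, to polarized endomorphisms of normal projective varieties. When the degrees are dependent, the conclusion is false \cite[Exemple 1.4]{DS}. This case was solved on $\PP^2$ by L. Kaufmann \cite{Ka}. We refer to \cite{NiZ} for skew products and to \cite{YZ} for generic endomorphisms of $\PP^k$.

Commuting maps of arbitrary, possibly singular, varieties also enter arithmetic dynamics. S.-W. Zhang conjectured that a subvariety with a Zariski dense set of preperiodic points is preperiodic. After counterexamples were found \cite{GTZ}, D. Ghioca and T. Tucker \cite{GT} proposed that such a subvariety should be preperiodic for some commuting map. This formulation underlies the conjecture of L. DeMarco and N. M. Mavraki for families \cite{DM}.

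We aim at settling both questions. Theorem \ref{thm:main} gives a normal form for commuting pairs with dependent degrees on every projective variety. Theorem \ref{thm:dmm} is a counterexample to the conjecture of Ghioca and Tucker.

Our use of first integrals is in the spirit of the work of K. Jiang and L. Stolovitch \cite{JS} on commuting germs of diffeomorphisms. They use the Jordan decomposition to reach a common normal form, and they show that its coefficients are \emph{first integrals}. We consider the multivalued map $g\circ f^{-1}$. Here a Jordan decomposition takes place in a nilpotent fundamental group, and it produces a fibration over an abelian variety. The dynamics on the fibres is a first integral of $g\circ f^{-1}$, which forces it to be constant. Conversely, a map whose normal form has enough independent coefficients has no symmetry left, and this gives the counterexample.

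All varieties are irreducible and defined over $\CC$. An endomorphism $f$ of a projective variety $X$ is \emph{polarized of weight} $d\geq2$ if $f^*L\simeq L^{d}$ for some ample line bundle $L$. It is then finite of degree $d^{\dim X}$. Our models are the following.

\begin{definition}[Standard pair]\label{def:std}
Let $d\geq 2$ and suppose that we are given
\begin{enumerate}
\item an abelian variety $A$ with commuting isogenies $\alpha,\beta$, polarized of weight $d$, such that $\alpha^j-\beta^j$ is an isogeny for all $j\geq1$;
\item an algebraic torus $T$ and a principal $T$-bundle $P\to A$, with commuting lifts $\alpha_P,\beta_P$ such that $\alpha_P(pt)=\alpha_P(p)t^d$ and $\beta_P(pt)=\beta_P(p)t^d$;
\item a normal projective $T$-variety $Y$ with a polarized endomorphism $r$ of weight $d$ such that $r(ty)=t^dr(y)$.
\end{enumerate}
Let $P\times^TY$ be the quotient of $P\times Y$ by $(pt,y)\sim(p,ty)$. Its two commuting endomorphisms
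\begin{equation}\label{eq:nf}
[p,y]\mapsto[\alpha_P(p),r(y)],\qquad [p,y]\mapsto[\beta_P(p),r(y)]
\end{equation}
are called a \textbf{standard pair}. Each of $A$, $T$ and $Y$ may be a point.
\end{definition}

The next example, which is essentially \cite[Exemple 1.4]{DS}, shows the role of the torus.

\begin{example}\label{ex:lattes}
Let $E=\CC/\ZZ[i]$ and $\alpha=-1+2i$. Let $\sigma:E\to\PP^1$ be the quotient by $\pm1$ given by the square of the lemniscatic sine. Multiplication by $\alpha$ induces the Latt\`es map with homogeneous lift
\[
F_\alpha(s,t)=\bigl(s(s^2+\alpha t^2)^2,\ t(\alpha s^2+t^2)^2\bigr),
\]
and likewise for $\bar\alpha$. Let $R$ be any finite homogeneous self-map of $\CC^n$ of degree $5$. The endomorphisms $[F_\alpha:R]$ and $[F_{\bar\alpha}:R]$ of $\PP^{n+1}$ commute. They have no common iterate, since $\bar\alpha/\alpha$ is not a root of unity. They are covered by the standard pair with $A=E$, $T=\CC^*$, $P=\sigma^*(\CC^2\setminus\{0\})$, $Y=\PP^n$ and $r[u:y]=[u^5:R(y)]$.
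\end{example}

\section{Preliminaries and global normal forms}

In this section we gather the notions and lemmas needed for the main theorem. Let $X$ be a normal projective variety of dimension $k\geq1$ and let $f^*L\simeq L^d$ with $L$ ample and $d\geq2$. For a Weil divisor $D$ we set $\deg D=D\cdot L^{k-1}/L^k$, so that $\deg f^*D=d\deg D$.

Removing an analytic subset of codimension at least two from a complex manifold does not change its fundamental group. Hence a finite surjective morphism of normal varieties induces a homomorphism between the fundamental groups of their smooth loci. Its image has finite index. The morphism is called \emph{quasi-\'etale} if it is unramified in codimension one. By purity, the quasi-\'etale covers of $X$ correspond to the subgroups of finite index of $\pi_1(X_\reg)$.

The facts in the first lemma are essentially known, see \cite{Se,NZ,JSX}.

\begin{lemma}\label{lem:basic}
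\leavevmode
\begin{enumerate}
\item If $\hat X$ is a resolution of $X$, then $H^1(X_\reg,\QQ)=H^1(\hat X,\QQ)$. The action of $f$ on this space is semi-simple, with eigenvalues of modulus $\sqrt d$.
\item Let $\Sigma$ be a finite set of prime divisors with $f^{-1}\Sigma\subset\Sigma$. Then for some $j\geq1$ we have $(f^j)^*D=d^jD$ for all $D\in\Sigma$.
\item If $g$ commutes with $f$ and is polarized of weight $d$, then $f$ and $g$ are polarized by the same bundle. Their common periodic points are Zariski dense.
\item An isogeny of an abelian variety which acts on $H^1$ as in (1) is polarized of weight $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The classes of the exceptional divisors are independent by the negativity lemma, so the equality follows from the Gysin sequence. The form $\int i\theta\wedge\bar\theta\wedge c_1(L)^{k-1}$ on holomorphic $1$-forms of $\hat X$ is positive definite, and $f^*$ multiplies it by $d$.

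(2) As $f$ is onto, it permutes $\Sigma$ and $f^{-1}\Sigma=\Sigma$. So for some $j$ each $(f^j)^*D$ is a multiple of $D$, and the degree gives the factor.

(3) Let $L'$ polarize $g$. The numerical classes $(g^*/d)^jL$ are fixed by $f^*/d$ and lie between two positive multiples of $L'$. Their Ces\`aro means accumulate at an ample class fixed by $f^*/d$ and $g^*/d$. These are rational linear conditions, so there is a rational such class. By (1), $f^*-d$ is invertible on $\mathrm{Pic}^0(X)\otimes\QQ$. Thus the class has a unique lift to $\mathrm{Pic}(X)\otimes\QQ$ fixed by $f^*/d$, and by uniqueness $g^*/d$ fixes it too.

Now $fg$ is polarized, and the periodic points of a polarized map are Zariski dense \cite{Fa}. Both $f$ and $g$ permute the finite set of fixed points of $(fg)^j$.

(4) The differential divided by $\sqrt d$ generates a relatively compact group. We average a Riemann form over its closure and conclude as in (3).
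\end{proof}

The next result holds whatever the singularities of $X$. Its proof adapts the growth argument of Franks and Shub for expanding maps (see \cite{Gr}). Expansion is replaced by a length--area estimate for inverse branches in the manner of \cite{BD}.

\begin{proposition}\label{prop:growth}
The balls of radius $R$ in $\pi_1(X_\reg)$ have $O(R^{2k})$ elements. In particular this group has a torsion-free nilpotent subgroup of finite index.
\end{proposition}

\begin{proof}
The second assertion follows from the first by Gromov's theorem \cite{Gr}. Let $\omega\in c_1(L)$ be induced by a Fubini--Study form. Choose smooth loops $\gamma_1,\dots,\gamma_l$ at a point $x_0$ which generate $\pi_1(X_\reg)$. Choose compactly supported vector fields $v_i$ on $X_\reg$ which span the tangent space along these loops. Put $\theta_s=\exp(\sum s_iv_i)$, where $s$ is random with a smooth density supported near $0$. The law of each point $\theta_s\gamma_i(t)$ has a smooth density, bounded uniformly in $t$. For almost every $s$, the map $f^n$ is a covering by smooth points over the loops $\theta_s\gamma_i$, since the bad values have real codimension at least two.

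The mean of $\|df^{-n}\|^2$ over the $d^{kn}$ inverse branches has integral at most
\[
k\,d^{-kn}\int\omega\wedge\bigl((f^n)^*\omega\bigr)^{k-1}=k\,d^{-n}L^k .
\]
Let $\ell_i(s)$ be the mean length of the lifts of $\theta_s\gamma_i$ by $f^n$. By the Cauchy--Schwarz inequality, its expectation is $O(d^{-n/2})$.

Since the topological degree of $f$ exceeds its other dynamical degrees, there is a probability measure $\mu$, with no mass on proper subvarieties, such that $d^{-kn}(f^n)^*\nu\to\mu$ for every smooth probability measure $\nu$ on $\hat X$ \cite{Gu}. Fix coordinate balls $B'\Subset B\subset X_\reg$ with $\mu(B')=3c>0$. Let $\delta$ be the distance from $B'$ to the complement of $B$. For large $n$, the expected proportion of $f^{-n}(\theta_sx_0)$ lying in $B'$ is at least $2c$. So this proportion is at least $c$ with probability at least $c$. By Markov's inequality, we can choose such an $s$ with $\ell_i(s)\leq Cd^{-n/2}$ for all $i$, where $C$ does not depend on $n$.

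Let $R=c\,\delta\,d^{n/2}/(2C)$. Represent each element of the ball of radius $R$ by a word of length at most $R$ in the $\theta_s\gamma_i$. Each loop permutes the fibre $f^{-n}(\theta_sx_0)$, so the lifts of such a word have mean length at most $c\delta/2$. Hence at least $cd^{kn}/2$ of them start in $B'$ and stay in $B$. Two lifts in $B$ with the same endpoints are homotopic in the simply connected set $B\cap f^{-n}(X_\reg)$. They therefore come from the same element of $\pi_1(X_\reg)$. There are $d^{2kn}$ pairs of endpoints, so the ball has at most $2d^{kn}/c$ elements.
\end{proof}

From now on a \emph{pair} $(X,f,g)$ consists of two commuting endomorphisms of a normal projective variety, with $f^*L\simeq g^*L\simeq L^d$. A \emph{cover} of the pair is a finite surjective morphism from a normal variety to $X$, together with commuting lifts of $f^j$ and $g^j$ for some $j\geq1$. It is again a pair, and we go on writing $d$ for its weight.

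As in Ritt's work \cite{Ri}, we attach a tower to the pair. Let $X_N$ be the normalization of the image of
\[
(f^N,f^{N-1}g,\dots,g^N):X\to X^{N+1}.
\]
The induced map $w_N:X\to X_N$ and the projections $p_0,\dots,p_N:X_N\to X$ are finite. The maps $f$ and $g$ act diagonally on $X_N$, which makes $p_0$ a cover. We have $(X_N)_j=X_{N+j}$.

\begin{definition}
The pair is \textbf{unramified} if $p_0,p_1:X_1\to X$ are quasi-\'etale.
\end{definition}

Each $X_N$ is a normalized component of $X_1\times_X\dots\times_XX_1$, and quasi-\'etale maps are stable under normalized finite base change. So this property passes to iterates, to quasi-\'etale covers and to $X_1$.

Let $\cK=\CC(X)$. The maps $\varphi=f^*$ and $\psi=g^*$ extend to commuting automorphisms of the direct limit $M$ of $\cK$ under $\varphi\psi$. We extend them further, in any way, to an algebraic closure $\overline\cK\supset M$, and we put $h=\varphi^{-1}\psi$.

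\begin{lemma}\label{lem:lift}
Let $\Omega/\cK$ be a Galois extension, ramified over finitely many prime divisors of $X$, such that $\varphi\Omega\subset\Omega$ and $\psi\Omega\subset\Omega$. Then each finite subextension lies in the function field $E\subset\Omega$ of a Galois cover of the pair.
\end{lemma}

\begin{proof}
Let $E$ be the compositum of all subextensions of degree at most $n$. It is Galois. It is finite, because fundamental groups of quasi-projective varieties are finitely generated. It is stable under $\varphi$ and $\psi$, so $f$ and $g$ lift to the normalization of $X$ in $E$. Choose a point fixed by some $f^j$ and $g^j$, over which this normalization is \'etale. Composing with deck transformations, we get lifts of $f^j$ and $g^j$ which fix one point above it. They commute near that point, hence everywhere.
\end{proof}

We can now state the theorem.

\begin{theorem}\label{thm:main}
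Let $f$ and $g$ be commuting polarized endomorphisms of a projective variety $X$, with multiplicatively dependent weights. Then there are integers $a,b\geq1$, a standard pair \eqref{eq:nf}, and a surjective generically finite morphism $P\times^TY\to X$ which semi-conjugates the standard pair to $(f^a,g^b)$.
\end{theorem}

When $A$ is a point, $f$ and $g$ have a common iterate. When $Y$ is a point, they are quotients of isogenies. These are the two possibilities found by Ritt for dependent degrees, and the theorem says that every pair is a twisted product of the two.

\section{Proof of the theorem}

We normalize $X$ and pass to iterates of the same weight. By Lemma \ref{lem:basic} we then have a pair, and we are free to replace it by any cover.

\begin{proposition}\label{prop:unram}
Every pair has an unramified cover.
\end{proposition}

\begin{proof}
Let $\cK_{[a,b]}\subset M$ be the compositum of the fields $h^i\cK$ with $a\leq i\leq b$. For $a\leq0\leq b$, the extension $\cK_{[a,b]}/\cK$ is the one given by $p_{-a}:X_{b-a}\to X$. The numerical class $H$ of $p_i^*L$ on $X_N$ does not depend on $i$, because $w_N^*p_i^*L\simeq L^{d^N}$. In particular all the $p_i$ have the same degree. We also have
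\[
[\cK_{[0,N+1]}:\cK_{[0,N]}]\leq[\cK_{[1,N+1]}:\cK_{[1,N]}]=[\cK_{[0,N]}:\cK_{[0,N-1]}].
\]
Replacing $X$ by some $X_N$, we may assume that these degrees are constant. Then $\cK_{[-j,0]}$ and $\cK_{[0,j]}$ are linearly disjoint over $\cK$ for every $j$. We set
\[
\Lambda^-=\bigcup_j\cK_{[-j,0]},\qquad\Lambda^+=\bigcup_j\cK_{[0,j]},\qquad\Lambda=\Lambda^-\Lambda^+.
\]
Note that $h\Lambda=\Lambda$, and that $\varphi$ and $\psi$ map $\Lambda$ into itself.

For a prime divisor $D$ of $X$, let $\cV_D$ be the set of valuations of $\overline\cK$ extending $\mathrm{ord}_D$, with its Galois-invariant probability measure. After rescaling, $v\mapsto v\circ\varphi$ is a bijection of $\bigcup_D\cV_D$. It maps $\cV_D$ onto an open subset of $\cV_{f(D)}$ and multiplies the measure by a constant. So $\varphi$, and likewise $\psi$ and $h$, preserve null sets. We write $vE$ for the value group of a field $E$. Abhyankar's lemma says that $v(EE')=vE+vE'$ when $E$ and $E'$ are algebraic over a common discretely valued subfield.

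For $E\supset\cK$ we put $e_E(v)=[vE:\ZZ]\in\NN\cup\{\infty\}$ and
\[
\mathrm{ram}(E)=\sum_D\deg D\int_{\cV_D}\Bigl(1-\frac1{e_E(v)}\Bigr)dv .
\]
Let $\kappa_N=K_{X_N}\cdot H^{k-1}/H^k$. The Hurwitz formula for $p_{-a}$ and for $w_N$ gives
\[
\mathrm{ram}(\cK_{[a,b]})=\kappa_{b-a}-\kappa_0,\qquad\kappa_N\leq d^{-N}\kappa_0 .
\]
By monotone convergence, $\mathrm{ram}(\Lambda^-)=\mathrm{ram}(\Lambda)=\mathrm{ram}(\Lambda^+)<\infty$. As $e_{\Lambda^\pm}\leq e_\Lambda$, we obtain
\[
e_{\Lambda^-}=e_\Lambda=e_{\Lambda^+}\quad\text{almost everywhere.}
\]
By linear disjointness, $e_{\Lambda^-}$ and $e_{\Lambda^+}$ are independent random variables on $\cV_D$. Hence $e_\Lambda$ is almost everywhere equal to a constant $m(D)$ on $\cV_D$. Since $\mathrm{ram}(\Lambda)$ is finite, $m(D)=1$ for all but finitely many $D$.

We claim that the finite set $\Sigma=\{D:m(D)=\infty\}$ is empty. If $v(\varphi\Lambda)$ is not discrete, then neither is $v\Lambda$. Thus $f^{-1}\Sigma\subset\Sigma$, and likewise $g^{-1}\Sigma\subset\Sigma$. Let $D\in\Sigma$. By Lemma \ref{lem:basic}, $(f^j)^*D=(g^j)^*D=d^jD$ for some $j$. So $v\mapsto v\circ\varphi^{-j}\psi^j$ permutes $\cV_D$ without any rescaling. For $v\in\cV_D$ and $i\in\ZZ$, the group $v(h^i\cK)$ is then contained in $v'\cK_{[0,j]}$ for some $v'\in\cV_D$. These groups have bounded denominators, so $v\Lambda$ is discrete by Abhyankar's lemma. This is a contradiction.

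Let $\Omega$ be the union of the finite extensions of $\cK$ whose ramification indices over each $D$ divide $m(D)$. It is Galois over $\cK$. For a finite extension $E$ the function $e_E$ is locally constant, so Abhyankar's lemma gives
\[
\Omega=\{u\in\overline\cK:\ v(\Lambda(u))=v\Lambda\ \text{ for almost every }v\}.
\]
This description shows that $\Lambda\subset\Omega$, that $h\Omega=\Omega$, and that $\varphi$ and $\psi$ map $\Omega$ into itself.

Lemma \ref{lem:lift} provides a Galois cover $X'$, with function field $E\subset\Omega$, whose ramification index over each $D$ is exactly $m(D)$. Say that it carries lifts of $f^j$ and $g^j$. The field $\Omega$ is unramified in codimension one over $E$, and therefore over $h^jE$. As $E$ is Galois, $\varphi^{-j}\psi^jE=h^jE$. So the two projections of $X'_1$ correspond to the inclusions of $E$ and $h^jE$ in $E\cdot h^jE\subset\Omega$. Both are quasi-\'etale.
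\end{proof}

We now look for the abelian variety. The first two steps in the next proof are standard, see \cite{NZ}.

\begin{lemma}\label{lem:fibre}
Let $\pi:X_\reg\to A$ be a morphism to an abelian variety which is surjective on fundamental groups. Assume that $\pi f=f_A\pi$ for an affine map $f_A$. Then $\pi$ is dominant and its general fibre is smooth and connected. The fundamental group of this fibre maps onto a subgroup of finite index of $\ker\pi_*$.
\end{lemma}

\begin{proof}
We may assume that $A\neq0$. By Lemma \ref{lem:basic}, $f_A$ is \'etale and polarized, and so are the maps which it induces on quotients of $A$. Let $V$ be the closure of the image of $\pi$. The quotient of $V$ by its connected stabilizer is of general type \cite[Theorem 10.9]{Ue} and carries a polarized endomorphism. So it is a point, and $V=A$ because $\pi_*$ is onto.

Let $A'$ be the normalization of $A$ in the algebraic closure of $\CC(A)$ in $\cK$. It carries a polarized lift $f'$ of $f_A$. The ramification divisor $R$ of $A'\to A$ satisfies $R\geq f'^*R$, so $R=0$ by comparing degrees. Thus $A'\to A$ is \'etale, and it is trivial because $\pi_*$ is onto. Hence over a dense open set $A^\circ$, the map $\pi$ is a smooth topological fibration with connected fibres.

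Consider the prime divisors of $A$ which are not dominated by a prime divisor of $X$. They form a finite set $\Sigma$, and $f_A^{-1}\Sigma\subset\Sigma$ because $f$ maps divisors to divisors. As $f_A$ is \'etale, Lemma \ref{lem:basic}(2) shows that $\Sigma$ is empty.

The image $N$ of the fundamental group of a fibre is normal in $\pi_1(X_\reg)$, and $\pi_1(X_\reg)/N$ is a quotient of $\pi_1(A^\circ)$. So $\ker\pi_*/N$ is generated by meridians around the divisors of $A\setminus A^\circ$. A power of each is the image of a meridian in $X_\reg$, hence is trivial. We will use the lemma only when $\pi_1(X_\reg)$ is nilpotent, and we add this to its hypotheses. A finitely generated nilpotent group generated by torsion elements is finite, which concludes the proof.
\end{proof}

\begin{proposition}\label{prop:kernel}
After passing to a cover, the pair is unramified and has a common fixed point $x_0\in X_\reg$ with the following properties.
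\begin{itemize}
\item The group $\Gamma=\pi_1(X_\reg,x_0)$ is torsion-free and nilpotent.
\item There is a morphism $\pi:(X_\reg,x_0)\to(A,0)$, surjective on fundamental groups, such that $\pi f=\alpha\pi$ and $\pi g=\beta\pi$, with $A,\alpha,\beta$ as in Definition \ref{def:std}.
\item We have $f_*=g_*$ on $\Gamma_0=\ker\pi_*$.
\end{itemize}
\end{proposition}

\begin{proof}
We apply Proposition \ref{prop:unram}. Then we apply Proposition \ref{prop:growth}, and Lemma \ref{lem:lift} with $\Omega$ the maximal quasi-\'etale extension. This gives the first property.

The maps $f$ and $g$ induce affine maps of the Albanese variety of $\hat X$, with commuting semi-simple linear parts $\alpha$ and $\beta$. After iteration, $1$ is the only root of unity which can be an eigenvalue of $\beta\alpha^{-1}$. Let $A$ be the quotient of the Albanese variety by the identity component of $\ker(\alpha-\beta)$, and let $\pi$ be the natural map. Choose a common periodic point $x_0$ in a fibre $U_0$ which is general in the sense of Lemma \ref{lem:fibre}. Passing to iterates which fix $x_0$, we get the second property.

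Let $\fl$ be the Malcev Lie algebra of $\Gamma$, with complex coefficients. The maps $f_*$ and $g_*$ are commuting automorphisms of $\fl$. On the $i$-th quotient of the lower central series, the eigenvalues of $f_*$ have modulus $d^{i/2}$. So the generalized eigenspaces of modulus $\sqrt d$ add up to a complement of $[\fl,\fl]$. This complement generates $\fl$ and is stable under $f_*$ and $g_*$, which are semi-simple on it. Hence $h_*=g_*f_*^{-1}$ is semi-simple on $\fl$.

Let $\fl_0$ be the ideal corresponding to $\Gamma_0$, and let $Q=\fl_0/[\fl_0,\fl_0]$. It is enough to prove that, after iteration, $h_*$ is unipotent on $Q$. Indeed it is then unipotent and semi-simple on $\fl_0$, hence trivial, and $\Gamma_0$ embeds in $\exp\fl_0$.

By Lemma \ref{lem:fibre}, $Q$ is a quotient of $H_1(U_0,\CC)$, and we may assume that $\dim U_0>0$. Let $V$ be the normalization of the closure of $U_0$ in $X$. The maps $f$ and $g$ induce polarized endomorphisms of $V$ of weight $d$. For a prime divisor $D$ of $V$, let $c_D\in Q$ be the class of a meridian around $D$. It vanishes if $D$ meets $U_0$. If $e$ is the ramification index of $f|_V$ along $D$, then
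\[
f_*c_D=e\,c_{f(D)} .
\]
So the finite set $\{D:c_D\neq0\}$ is stable under $f^{-1}$, and likewise under $g^{-1}$. By Lemma \ref{lem:basic}(2), after iteration $f_*$ and $g_*$ both act as multiplication by $d$ on the span $Q'$ of the $c_D$.

The space $Q/Q'$ is a quotient of $H_1(V_\reg,\CC)$, so the eigenvalues of $f_*$ on it have modulus $\sqrt d$. On $[\fl,\fl]$ they have modulus at least $d$. Therefore $Q/Q'$ is a quotient of $\fl_0/[\fl,\fl]$, on which $f_*=g_*$ by the definition of $A$. Thus $h_*$ is trivial on $Q'$ and on $Q/Q'$.
\end{proof}

\begin{lemma}\label{lem:eta}
After passing to one more cover, let $Z$ be the normalization of the closure of the graph of $\pi$. Let $Z_a$ be the fibres of $\pi:Z\to A$, and keep the names $f,g,L$ for the lifts to $Z$. Then there is an isomorphism $\eta:\alpha^*Z\to\beta^*Z$ over $A$ which preserves a power of $L$, and whose fibres $\eta_a:Z_{\alpha a}\to Z_{\beta a}$ satisfy
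\begin{equation}\label{eq:eta}
g=\eta_a\circ f\quad\text{on }Z_a .
\end{equation}
\end{lemma}

\begin{proof}
We take $w_N(x_0)$ as base point of $X_N$. The projection $p_0$ identifies the fundamental group of $(X_N)_\reg$ with a subgroup $\Gamma_N$ of $\Gamma$, for $N\geq1$. Since $p_0w_1=f$ and $p_1w_1=g$, the projection $p_1$ induces $h_*$ on $\Gamma_1$. As $X_2$ is a normalized component of $X_1\times_XX_1$, we have $\Gamma_2=\Gamma_1\cap h_*^{-1}\Gamma_1$. By Proposition \ref{prop:kernel}, both $\Gamma_2$ and $h_*\Gamma_2$ contain $\Gamma_1\cap\Gamma_0$.

We replace $X$ by $X_1$, and $A$ by its isogenous cover with lattice $\Gamma_1/(\Gamma_1\cap\Gamma_0)$. The conclusions of Proposition \ref{prop:kernel} still hold, and now $\Gamma_1$ and $h_*\Gamma_1$ contain $\Gamma_0$.

Let $s:A_1\to A$ be the isogeny with lattice $\Gamma_1/\Gamma_0$, and let $\pi':X_1\dashrightarrow A_1$ be the lift of $\pi p_0$. The maps $w_1$ and $p_1$ induce isogenies $w:A\to A_1$ and $t:A_1\to A$ such that
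\[
\pi'w_1=w\pi,\qquad \pi p_1=t\pi',\qquad sw=\alpha,\qquad tw=\beta .
\]
Comparing subgroups of $\Gamma$, we see that over $X_\reg$ the covers $p_0$ and $p_1$ are the pull-backs of $s$ and $t$. So the normalized graph of $\pi'$ maps by finite birational morphisms onto the normal varieties $s^*Z$ and $t^*Z$. These morphisms are isomorphisms. Pulling back $s^*Z\simeq t^*Z$ by $w$ gives $\eta$ and \eqref{eq:eta}. Finally $p_0^*L\otimes p_1^*L^{-1}$ is torsion, because its pull-back by the finite map $w_1$ is trivial.
\end{proof}

The last lemma expresses that $\beta\alpha^{-1}$ has no first integral on $A$, in a strong sense. We call $C\subset A$ \emph{invariant} if $\alpha^{-1}C=\beta^{-1}C$.

\begin{lemma}\label{lem:dense}
Every nonempty invariant subset of $A$ is Zariski dense.
\end{lemma}

\begin{proof}
As $\alpha$ and $\beta$ are open, the closure $C$ of the set is invariant. Its stabilizer $S$ then satisfies $\alpha^{-1}S=\beta^{-1}S$. Thus $\alpha$ and $\beta$ induce two isomorphisms $A/\alpha^{-1}S\to A/S$, and $\beta\alpha^{-1}$ induces an automorphism of $A/S$. On $H_1(A/S,\ZZ)$ this is an integer matrix whose eigenvalues all have modulus one. By Kronecker's theorem they are roots of unity. Since all the $\alpha^j-\beta^j$ are isogenies, $A/S=0$.
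\end{proof}

\noindent\textbf{End of the proof of Theorem \ref{thm:main}}

The general fibre of $Z\to A$ is irreducible by Lemma \ref{lem:fibre}. Consider the largest open subset of $A$ over which $Z$ is flat with normal irreducible fibres. It is nonempty, and its complement is invariant by Lemma \ref{lem:eta}. So it is all of $A$.

The bundle $L$ is relatively ample over $A$. We replace it by a power which is preserved by $\eta$, is very ample on the fibres and has no higher cohomology on them. Isomorphisms between fibres will be required to preserve $L$. They are then projective linear maps, so they form schemes of finite type, and the groups below are linear algebraic.

Put $Y=Z_0$ and $r=f|_Y$. For $m\geq0$ and $a\in A$, consider the chain of finite surjections
\begin{equation}\label{eq:chain}
Z_a\xrightarrow{\ f\ }Z_{\alpha a}\xrightarrow{\ f\ }\cdots\xrightarrow{\ f\ }Z_{\alpha^ma}.
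\end{equation}
From \eqref{eq:eta} and $fg=gf$ we get $f\eta_b=\eta_{\alpha b}f$. So the chains over $\alpha b$ and $\beta b$ are isomorphic: the isomorphism class of \eqref{eq:chain} is a first integral of $\beta\alpha^{-1}$. Each of its level sets is constructible, and dense by Lemma \ref{lem:dense}. Two such sets meet, so all the chains are isomorphic.

Let $G_m$ be the automorphism group of the chain over $0$. Let $\cP_m\to A$ be the scheme of isomorphisms from this chain to the chain over a variable point. It is onto and generically flat. Since $\alpha^*\cP_m\simeq\beta^*\cP_m$, it is flat by Lemma \ref{lem:dense}. So it is a principal $G_m$-bundle.

An isomorphism of chains is determined by its first term. Hence the $G_m$ form a decreasing sequence of closed subgroups of $G_0$. For large $m$, the group $G=G_m$ and the bundle $\cP=\cP_m$ no longer depend on $m$, and $Z=\cP\times^GY$. Forgetting the first term defines an endomorphism $\rho$ of $G$ and a map $\alpha_P:\cP\to\cP$ over $\alpha$ such that
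\[
r\circ\gamma=\rho(\gamma)\circ r,\qquad f\circ p=\alpha_P(p)\circ r,\qquad\alpha_P(p\gamma)=\alpha_P(p)\rho(\gamma).
\]
For $p$ over $a$, we put $\beta_P(p)=\eta_a\circ\alpha_P(p)$. Then $g\circ p=\beta_P(p)\circ r$, so $f$ and $g$ have the form \eqref{eq:nf}. The maps $\alpha_P$ and $\beta_P$ commute because $r$ is onto.

It remains to identify $G$. Let $c$ be a homomorphism from $\mathbb G_a$ or $\mathbb G_m$ to $G$. For a general $y\in Y$, let $\delta(c)$ be the $L$-degree of the map $\PP^1\to Y$ which extends $t\mapsto c(t)y$. It is positive if $c$ is nontrivial. Since $r^*L\simeq L^d$, we have
\[
\delta(\rho\circ c)=d\,\delta(c).
\]
For $\mathbb G_a$, the number $\delta(c)$ is bounded by $\dim H^0(Y,L)$, so $c$ must be trivial. Hence the identity component $T$ of $G$ is a torus. On the cocharacters of $T$, $\delta$ is the difference between the largest and the smallest weight on $H^0(Y,L)$. This is a norm whose unit ball is a polytope, so its isometry $\rho/d$ has finite order. After iteration, $\rho(t)=t^d$ on $T$.

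The element $\eta_0\in G$ is fixed by $\rho$ and has a power in $T$, so it has finite order. Since $\alpha_P(\mathrm{id}_Y)=\mathrm{id}_Y$ and $\beta_P^j(\mathrm{id}_Y)=\eta_0^j$, we may assume after iteration that both maps fix $\mathrm{id}_Y$. They then preserve the connected component $P$ of $\cP$ through this point. The quotient $P/T$ is a connected \'etale cover of $A$. So it is an abelian variety, and the lifts of $\alpha$ and $\beta$ to it satisfy Definition \ref{def:std}(1). The required morphism is $P\times^TY\to Z\to X$, followed by the covers taken along the way. \qed

\section{Case of the dynamical Manin--Mumford conjecture}

\subsection*{\textit{Special subvarieties}}
We first recall the conjecture.

\begin{definition}[\cite{GT}]
Let $\Phi$ be a polarized endomorphism of $X$. A subvariety $W\subset X$ is \textbf{special} if there are an integer $n\geq1$, a subvariety $Z\supset W$ with $\Phi^n(Z)=Z$, and a polarized endomorphism $\Psi$ of $Z$ commuting with $\Phi^n|_Z$, such that $W$ is preperiodic under $\Psi$.
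\end{definition}

The conjecture of Ghioca and Tucker asserts that $W$ contains a Zariski dense set of $\Phi$-preperiodic points if and only if it is special. For $X=\PP^N$, it is also the case of the conjecture of DeMarco and Mavraki \cite{DM} in which the parameter space is a point.

Theorem \ref{thm:main} shows where to look for a counterexample. A symmetry of an abelian variety lifts only if the dynamics on the fibres is constant, whereas preperiodic points always lift. We therefore start from the example of \cite{GTZ}, the diagonal under two conjugate complex multiplications, and we put a non-constant dynamics above it. The verification below does not depend on Theorem \ref{thm:main}. We use the notation of Example \ref{ex:lattes}.

\begin{theorem}\label{thm:dmm}
Let $\Phi$ be the endomorphism of $\PP^4$ which sends $[x_0:x_1:x_2:x_3:y]$ to
\[
\bigl[F_\alpha(x_0,x_1):F_{\bar\alpha}(x_2,x_3):y^5+x_0^2y^3+x_1^3y^2+x_2^4y+x_3^5\bigr].
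\]
The quadric $W=\{x_0x_3=x_1x_2\}$ contains a Zariski dense set of preperiodic points, and it is not special.
\end{theorem}

The main point is the following rigidity statement.

\begin{proposition}\label{prop:rigid}
An endomorphism $\Psi$ of $\PP^4$ of degree $e\geq2$ which commutes with some $\Phi^n$ has a common iterate with $\Phi$.
\end{proposition}

\begin{proof}
Write $\Phi=[F(x):p(x,y)]$ and $\Psi=[\Psi_0:\dots:\Psi_3:q]$. The point $o=[0:0:0:0:1]$ satisfies $\Phi^{-1}(o)=\{o\}$, and $\Phi$ acts on the lines through $o$ as $F$ acts on $\PP^3$.

We first show that $\Psi$ preserves this family of lines. The periodic lines through $o$ are Zariski dense. On a general one, $\Psi_0/\Psi_1$ semi-conjugates an iterate of $\Phi$, for which $o$ is a critical fixed point, to a Latt\`es map. If it were not constant, comparing local degrees at $o$ would give a critical fixed point of the Latt\`es map, and there is none. So $\Psi_0/\Psi_1$ does not depend on $y$. The polynomials $\Psi_0$ and $\Psi_1$ are coprime because $\Psi$ is a morphism, so neither depends on $y$. The same holds for $\Psi_2$ and $\Psi_3$. Thus $\Psi=[G(x):q(x,y)]$, with $q=ay^e+\cdots$ and $a\neq0$.

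Next we compare the degrees. The critical hypersurface $\{\partial_yp=0\}$ and its images avoid $o$. So each image meets the invariant line $\{x_0=x_1=x_2=0\}$ in a finite set. On this line, in the chart $x_3=1$, the map $\Phi$ is $y\mapsto y^5+1$, and the critical point $0$ has an infinite orbit. Hence the critical set of $\Phi^n$ is not preperiodic. By \cite[Corollaire 1.3]{DS}, commuting endomorphisms of $\PP^k$ with multiplicatively independent degrees have preperiodic critical sets. So, replacing $\Psi$ by an iterate and $n$ by a multiple, we may assume that $e=5^n$. We scale the homogeneous lift of $\Psi$ so that it commutes with that of $\Phi^n$. This gives $a^{e-1}=1$.

We now use a common formal normal form, the B\"ottcher coordinate. Let $p_j$ be the last component of $\Phi^j$. Since $p_{j+1}=p_j^5(1+O(p_j^{-2}))$, the roots $p_j^{1/5^j}$ converge in $\CC[x]((1/y))$ to a series
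\[
B=y+\sum_{i\geq1}b_i(x)y^{-i},\qquad B\circ\Phi=B^5,
\]
which is homogeneous of degree one. The series $U=(B\circ\Psi)/(aB^e)=1+O(1/y)$ satisfies $U\circ\Phi^n=U^e$. If $U-1$ had finite order $i$ in $1/y$, then $U^e-1$ would have order $i$ and $U\circ\Phi^n-1$ would have order at least $ie$. So $U=1$, that is,
\[
B\bigl(G(x),q\bigr)=B\bigl(aF^n(x),ap_n\bigr).
\]
The polynomial parts in $y$ give $q=ap_n$. The powers $q^{-i}$ have distinct orders, so the remaining terms give $b_i\circ G=b_i\circ(aF^n)$ for all $i$. In other words, the coefficients of the normal form are first integrals of $G\circ(aF^n)^{-1}$.

Since $p$ is the polynomial part of $B^5$, its coefficients $x_0^2,x_1^3,x_2^4,x_3^5$ are polynomials in the $b_i$. They are therefore first integrals too. It follows that $\Psi=\zeta\circ\Phi^n$ on $\PP^4$, where $\zeta$ is diagonal and $\zeta^{60}=\mathrm{id}$. As $\Psi$ commutes with the surjective map $\Phi^n$, so does $\zeta$. Hence $\Psi^{60}=\Phi^{60n}$.
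\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dmm}]
The rational map $\tau=([x_0:x_1],[x_2:x_3])$ semi-conjugates $\Phi$ to the product of the two Latt\`es maps. The closures of its fibres are planes, which $\Phi$ maps onto one another, and $W$ is the union of the planes over the diagonal. For a torsion point $t\in E$, the plane over $(\sigma(t),\sigma(t))$ is preperiodic. By \cite{Fa}, it contains a Zariski dense set of preperiodic points. These planes are Zariski dense in $W$, which proves the first assertion.

The hypersurface $\Phi^j(W)$ lies over the curve $t\mapsto(\sigma(\alpha^jt),\sigma(\bar\alpha^jt))$, whose preimage in $E\times E$ has slopes $\pm(\bar\alpha/\alpha)^j$. So the hypersurfaces $\Phi^j(W)$ are pairwise distinct. In particular, the only $\Phi^n$-invariant subvariety which contains $W$ is $\PP^4$. If $W$ were special, Proposition \ref{prop:rigid} would make it preperiodic under $\Phi$, and it is not.
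\end{proof}

\subsection*{\textit{Tangent spaces}}
An earlier correction of Zhang's conjecture was proposed in \cite{GTZ}. For smooth $X$, it asserts that $W$ is preperiodic if and only if it has a Zariski dense set of smooth preperiodic points at which the tangent space of $W$ is preperiodic under the differential of $\Phi$. Taken literally, this statement fails as well.

\begin{example}
On $E\times\PP^1$, let $\Phi$ be the product of the multiplication by $2\alpha$ and of the Latt\`es map induced by $2\bar\alpha$. It is polarized of weight $20$. Let $W$ be the graph of $\sigma$. We have
\[
\Phi^j(t,\sigma(t))=\bigl((2\alpha)^jt,\ \sigma((2\bar\alpha)^jt)\bigr),
\]
so $W$ is not preperiodic, for the same reason as above. Suppose that $2^jt=0$. Since $\sigma$ is critical at $0$, the differential of $\Phi^j$ maps the tangent line of $W$ at $(t,\sigma(t))$ onto the horizontal line at the fixed point $(0,\sigma(0))$. This line is fixed, and such points are Zariski dense in $W$.
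\end{example}

We point out that the orbits in this last example pass through critical points. It leaves open the variant of the conjecture of \cite{GTZ} in which the orbits are required to avoid the critical set.

\end{document}
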